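\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\Norm}{\mathcal{N}}
\newcommand{\idp}{\mathfrak{p}}
\newcommand{\idr}{\mathfrak{r}}
\newcommand{\idm}{\mathfrak{m}}
\newcommand{\eps}{\epsilon}

\begin{document}

\title[Torsion in class groups of most quadratic fields]
{Torsion in class groups of most quadratic fields and dihedral extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  The obstruction to Malle's conjecture for the dihedral group $D_\ell$ is the
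  $\ell$--torsion in class groups of quadratic fields. The bounds in the literature
  improve the exponent of the class number bound by $O(1/\ell)$. We improve it by
  $\ell^{-\gamma}$ for every $\gamma>1/(1+\log 2)=0.5906\ldots$ and all large $\ell$,
  on average over an explicit set of quadratic fields whose density tends to $1$ with
  $\ell$. The proof is uniform in $\ell$. It also shows that the class group of almost
  every imaginary quadratic field $\Q(\sqrt d)$ has exponent larger than
  $(\log|d|)^{1+\log2-\eps}$.
\end{abstract}

\maketitle

\section{Introduction}
Let $\ell$ be an odd prime and let $G$ be the dihedral group of order $2\ell$, either as
$D_\ell\leq S_\ell$ or in its regular representation $D_\ell(2\ell)\leq S_{2\ell}$. Write
$Z(G;x)$ for the number of fields in $\bar\Q$ with Galois group $G$ and absolute
discriminant at most $x$, and put
$$a(D_\ell):=\frac{2}{\ell-1},\qquad a(D_\ell(2\ell)):=\frac1\ell .$$
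For these groups the conjecture of Malle \cite{Ma} reads as follows.

\begin{conjecture}[Malle]
  There is a constant $c(G)>0$ with $Z(G;x)\sim c(G)x^{a(G)}$.
\end{conjecture}

The difficulty lies in the class group of the quadratic subfield of the normal closure.

\begin{definition}
  Let $d\ne1$ be a squarefree integer and $n\geq1$.
  \begin{enumerate}
  \item $\Cl_d$ is the class group of $\Q(\sqrt d)$, and $h_n(d):=\#\Cl_d[n]$.
  \item $R_d$ is the regulator of $\Q(\sqrt d)$, where $R_d:=1$ for $d<0$.
  \item $I_n(d):=(\Cl_d:\Cl_d[n])\,R_d$.
  \end{enumerate}
\end{definition}

Sums over $d$ always run over squarefree integers different from $1$. The class number
formula gives
\begin{equation}\label{eq:triv}
  h_n(d)\,I_n(d)=\#\Cl_d\cdot R_d\ll |d|^{1/2}\log(2|d|).
\end{equation}
Kl\"uners \cite{Kl} proved that $Z(G;x)\gg x^{a(G)}$. He derived the matching upper bound
from the estimate $\sum_{|d|\le x}h_\ell(d)\ll x$, which the Cohen--Lenstra heuristics
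\cite{CoLe} predict and which Davenport and Heilbronn \cite{DaHe} proved for $\ell=3$.
Unconditionally, \eqref{eq:triv} bounds this sum by $x^{3/2+\eps}$, and this led him to
$Z(G;x)\ll x^{3a(G)/2+\eps}$.

For general $\ell$, later improvements rest on a lemma of Ellenberg and Venkatesh
\cite{ElVe}. It gives $h_\ell(d)\ll|d|^{1/2-1/(2\ell)+\eps}$ as soon as enough small primes
split; see \cite{FSW} for recent work on that hypothesis. On average, Heath-Brown and
Pierce \cite{HBP} lowered the exponent $3/2$ by $3/(2\ell+2)$ for imaginary fields and
$\ell\geq5$. After work of Frei and Widmer \cite{FrWi} and of Koymans and Thorner
\cite{KoTh}, Chan and Koymans \cite{ChKo} obtained the same for real fields. All these
savings have order $1/\ell$. The reason is that the $\ell$th power of a prime ideal is
visibly non-principal only while its norm is smaller than about $|d|$.

In this paper we go well beyond that range for most quadratic fields. Put
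$$\gamma_0:=\frac1{1+\log2}=0.5906\ldots$$
and let $\gamma>\gamma_0$. For every large $n$ we define a set $\A_n$ of squarefree integers
by a condition on the sizes of their prime factors. It misses a proportion $O(n^{-c})$ of all
$d$, where $c>0$, and we prove
$$\sum_{d\in\A_n,\ |d|\le x}h_n(d)\ll x^{3/2-n^{-\gamma}}$$
(Theorem \ref{main}). This gives the corresponding bounds for the mean $\ell$--rank over all
quadratic fields (Corollary \ref{rank}) and for dihedral fields with quadratic resolvent in
$\A_\ell$ (Theorem \ref{dihedral}). We do not prove Malle's conjecture. Nor do we improve the
bound for the full sum $\sum_{|d|\le x}h_\ell(d)$, since the method says nothing when $d$ is
prime.

The integer $n$ may grow with $x$. As a consequence, the exponent of $\Cl_d$ exceeds
$(\log|d|)^{1+\log2-\eps}$ for almost all $d<0$ (Theorem \ref{exponent}). The classical lower
bound has order $\log|d|/\log\log|d|$. It is due to Boyd and Kisilevsky \cite{BoKi} and to
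Weinberger \cite{We} under the generalized Riemann hypothesis, and to Pappalardi \cite{Pa} for
almost all $d$. The closest result beyond the classical range that we can cite concerns Pell's
equation. By the determinant method, Diao \cite{Di} showed that the logarithm of its
fundamental solution is almost always at least $(\log d)^{3/2-\eps}$.

Our method is different. As in \cite{ElVe}, large torsion produces an element of norm $1$ with
a known denominator. If this happens for many $d$, then two such elements can be chosen whose
product is a square in the compositum. The square root has half the height, and the step can be
repeated once for each sufficiently large prime factor of $d$. Eventually the height is too small
for the ramification that remains. A single step is familiar from the units of biquadratic fields.
The idea of dividing by $2$ repeatedly along a box of quadratic twists, while removing the
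obstructions by the pigeonhole principle, comes from Smith's work on $2^\infty$--class groups
\cite{Sm}. The counting follows Erd\H{o}s's argument for finding boxes in dense sets \cite{Er}.

\section{Traces with prescribed denominator}
\label{sec:traces}

It is convenient to replace an element $\xi$ of relative norm $1$ by its trace $\xi+\xi^{-1}$.
We write $\Norm$ for the absolute norm and $\omega(t)$ for the number of primes dividing $t$.

\begin{definition}
  Let $F$ be a number field, $\idm\neq0$ an integral ideal of $F$, $d$ a squarefree integer and
  $t$ an odd positive integer. An element $\tau\in F$ is a \emph{$(d,t,\idm)$--trace} if:
  \begin{enumerate}
  \item[(T1)] $\max(0,-v_\idp(\tau))=v_\idp(\idm)$ for all prime ideals $\idp$ of $F$;
  \item[(T2)] every image of $\tau$ in $\mathbb C$ equals $\xi+\xi^{-1}$ for some $\xi$ with
    $e^{-1}\le|\xi|\le e$;
  \item[(T3)] $\tau^2-4\in d\cdot F^{\times2}$;
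  \item[(T4)] $v_\idp(\tau-2)>0$ for all $\idp\mid t$.
  \end{enumerate}
\end{definition}

The first lemma is a form of the pigeonhole argument of \cite{ElVe}.

\begin{lemma}\label{lem:start}
  Suppose that more than $5I_n(d)$ primes up to $y$ split in $\Q(\sqrt d)$. Then there are distinct
  primes $r_1,r_2\le y$ and a rational number which is a $(d,t,(r_1r_2)^n\Z)$--trace for every odd
  positive divisor $t$ of $d$.
\end{lemma}
\begin{proof}
  Choose one prime ideal above each of the split primes. More than $5R_d$ of these ideals lie in
  the same coset of $\Cl_d[n]$. We claim that two of them satisfy
  \begin{equation}\label{eq:beta}
    (\idr_1/\idr_2)^n=(\beta)\quad\mbox{with}\quad\bigl|\log|\beta/\bar\beta|\bigr|\le1 .
  \end{equation}
  For $d<0$ any two will do. For $d>0$ fix one of the ideals, say $\idr_0$, and write
  $(\idr/\idr_0)^n=(\beta_\idr)$ for each of them. Multiplying $\beta_\idr$ by units changes
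  $\log|\beta_\idr/\bar\beta_\idr|$ by arbitrary multiples of $2R_d$. Since $R_d>1/3$, the circle
  $\R/2R_d\Z$ is covered by at most $2R_d+1\le5R_d$ arcs of length at most $1$. Two of the values
  lie in one arc, and \eqref{eq:beta} follows.

  Let $r_i:=\Norm(\idr_i)$, $\xi:=\beta/\bar\beta$ and $\tau:=\xi+\xi^{-1}=\xi+\bar\xi\in\Q$. The
  valuation of $\xi$ is $\pm n$ at the four prime ideals above $r_1r_2$ and $0$ elsewhere. This
  gives (T1) and shows that $\xi\neq\bar\xi$. Hence $\tau^2-4=(\xi-\bar\xi)^2$ satisfies (T3).
  Condition (T2) holds by \eqref{eq:beta}. At a ramified prime ideal $\beta$ is a unit and
  conjugation acts trivially on the residue field. So $\xi\equiv1$ there, which proves (T4).
\end{proof}

A trace in a field of large degree must have a large denominator.

\begin{lemma}\label{lem:end}
  Suppose that a field $F$ of degree $g$ contains a $(d,t,\idm)$--trace. Let $q$ be a positive
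  divisor of $d$ whose prime factors are unramified in $F$. Then $(q/10)^g\le\Norm(\idm)^2$.
\end{lemma}
\begin{proof}
  Let $\tau$ be the trace. The ideal $(\tau^2-4)\idm^2$ is integral and non-zero. By (T3) it has
  odd valuation at every $\idp\mid q$, so it is divisible by $q$. By (T2) all conjugates of
  $\tau^2-4$ have absolute value at most $(e+e^{-1})^2<10$. Now take norms.
\end{proof}

Next we double the degree without changing the norm of the denominator. Let
$$U_t:=\{\rho\in F^\times: v_\idp(\rho-1)>0\mbox{ for all }\idp\mid t\}.$$
For a $(d,t,\idm)$--trace $\tau$ we have $(\tau+2)/4\in U_t$. We call the class of this element in
$U_t/U_t^2$ the \emph{$t$--type} of $\tau$.

\begin{lemma}\label{lem:double}
  Let $\tau'\in F$ be a $(d',t,\idm)$--trace and $\tau''\in F$ a $(d'',t,\idm)$--trace of the same
  $t$--type. Assume that $E:=F(\sqrt{d'd''})$ is different from $F$. Then all prime divisors of
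  $\idm$ split in $E$, and $E$ contains a $(d',t,\mathfrak M)$--trace. Here $\mathfrak M$ arises
  from $\idm$ by replacing each prime divisor with one of the two prime ideals above it. In
  particular $\Norm(\mathfrak M)=\Norm(\idm)$.
\end{lemma}
\begin{proof}
  Since the types agree, there is $u\in4U_t$ with $u^2=(\tau'+2)(\tau''+2)$. Then (T3) shows that
  $(\tau'-2)(\tau''-2)\in d'd''F^{\times2}$. Let $w\in E\setminus F$ be a square root of this number
  and put $\tau:=(u+w)/2$. The minimal polynomial of $\tau$ over $F$ is
  $$f(X)=X^2-uX+\tau'+\tau''.$$

  If $\idp\nmid\idm$, then $f$ is integral at $\idp$, and so is $\tau$. If $v_\idp(\idm)=m>0$, then
  $v_\idp(u)=-m$ and $v_\idp(\tau'+\tau'')\ge-m$. By the Newton polygon, one root of $f$ has
  valuation $-m$ and the other one is integral. Thus $\idp$ splits in $E$, and (T1) holds with an
  ideal $\mathfrak M$ of the stated form.

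  Fix an embedding of $E$ into $\mathbb C$ and write $\tau'=a^2+a^{-2}$, $\tau''=b^2+b^{-2}$ with
  $e^{-1/2}\le|a|,|b|\le e^{1/2}$. After changing the sign of $a$ if necessary, we have
  $u=(a+a^{-1})(b+b^{-1})$. The roots of $f$ are then $ab+(ab)^{-1}$ and $a/b+b/a$, which gives (T2).

  For (T3) we compute
  $$\tau^2-4=\frac{\tau'\tau''-4+uw}{2}
    =\frac{\tau'^2-4}{4}\left(\frac{u}{\tau'+2}+\frac{w}{\tau'-2}\right)^2 .$$
  The bracket is non-zero because $w\notin F$. Finally $f\equiv(X-2)^2$ modulo every $\idp\mid t$,
  and (T4) follows.
\end{proof}

To apply this we need to know that there are few types, even when $d$ varies. This is the purpose
of (T4).

\begin{lemma}\label{lem:types}
  Let $F$ be $\Q$ or a compositum of quadratic fields, of degree $g$, and fix $t$ and $\idm$. Let $S$
  be a finite set of primes containing $2$, the primes ramified in $F$ and those dividing
  $\Norm(\idm)$. Consider the $(d,t',\idm)$--traces in $F$ for all pairs $(d,t')$ such that $t\mid t'$
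  and every prime factor of $d$ lies in $S$ or divides $t'$. Together they have at most
  $2^{g(\#S+1+\omega(t))}$ different $t$--types.
\end{lemma}
\begin{proof}
  Let $\tau$ be such a trace and $\idp$ a prime ideal not lying above $S$. If $\idp\mid t'$, then
  $\tau+2$ is a unit at $\idp$. Otherwise $v_\idp(\tau^2-4)$ is even and one of $\tau\pm2$ is a unit.
  In both cases $v_\idp(\tau+2)$ is even. Therefore $F(\sqrt{\tau+2})$ lies in the maximal
  $2$--extension of $\Q$ unramified outside $S\cup\{\infty\}$.

  The Galois group of that extension has $\#S+1$ generators, as its Frattini quotient corresponds to
  $\Q(\sqrt{-1},\sqrt p:p\in S)$. By Schreier's bound a subgroup of index $g$ needs at most
  $g(\#S+1)$ generators. Hence $\tau+2$ lies in one of at most $2^{g(\#S+1)}$ classes of
  $F^\times/F^{\times2}$.

  It remains to bound the kernel of $U_t/U_t^2\to F^\times/F^{\times2}$. If $\rho^2\in U_t$, then
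  $\rho\equiv\pm1$ modulo each $\idp\mid t$, and these signs determine $\rho$ modulo $U_t$. So the
  kernel has at most $2^{g\omega(t)}$ elements.
\end{proof}

We now iterate Lemma \ref{lem:double}. The density of a subset of a finite set is its relative
size, and an empty product of sets consists of one point.

\begin{proposition}\label{prop:box}
  Let $k\geq1$, let $q$ be a squarefree integer, and let $M=(r_1r_2)^n$ with distinct primes
  $r_1,r_2$. Let $z\ge\max(2^{\omega(q)},2^{2k+5})$, and let $J_1,\ldots,J_k$ be finite sets of
  integers with $\#J_j\ge z^{2^{j-1}(j+8)}$. Suppose that $T\subseteq J_1\times\cdots\times J_k$ has
  density at least $z^{-7}$, and that for each $(p_1,\ldots,p_k)\in T$:
  \begin{enumerate}
  \item the $p_j$ are distinct odd primes not dividing $q$;
  \item $\Q$ contains a $(qp_1\cdots p_k,\ p_1\cdots p_k,\ M\Z)$--trace.
  \end{enumerate}
  Then $(|q|/20)^{2^k}\le M^2$.
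\end{proposition}
\begin{proof}
  For $j=0,\ldots,k$ we construct primes $p_1',p_1'',\ldots,p_j',p_j''$, an ideal $\idm_j$ of
  $$F_j:=\Q\Bigl(\sqrt{p_1'p_1''},\ldots,\sqrt{p_j'p_j''}\Bigr)$$
  with norm $M$ and exactly two prime divisors, and a set
  $T_j\subseteq J_{j+1}\times\cdots\times J_k$ of density $\theta_j\ge z^{-2^j(j+7)}$. They will have
  the following properties for every $(p_{j+1},\ldots,p_k)\in T_j$.
  \begin{enumerate}
  \item[(a)] The numbers $p_1',p_1'',\ldots,p_j',p_j'',p_{j+1},\ldots,p_k$ are distinct odd primes not
    dividing $q$.
  \item[(b)] $F_j$ contains a
    $(qp_1'\cdots p_j'\,p_{j+1}\cdots p_k,\ p_{j+1}\cdots p_k,\ \idm_j)$--trace.
  \end{enumerate}
  We start with $T_0:=T$. Let $j<k$, and choose a trace as in (b) for each element of $T_j$. Put
  $P:=\#J_{j+1}$ and $B:=\#(J_{j+2}\times\cdots\times J_k)$.

  For $y=(p_{j+2},\ldots,p_k)$ let $r(y)$ be the number of $p$ with $(p,y)\in T_j$, and let
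  $t:=p_{j+2}\cdots p_k$. If $r(y)>0$, apply Lemma \ref{lem:types} with the set $S$ of primes dividing
  $2qMp_1'p_1''\cdots p_j'p_j''$. We have $\#S+1+\omega(t)\le\omega(q)+2k+2$. So the $r(y)$ traces
  belonging to $y$ have at most
  $$K:=2^{2^j(\omega(q)+2k+2)}$$
  different $t$--types. By our assumptions on $z$ and $P$,
  \begin{equation}\label{eq:K}
    8K\le z^{2^{j+1}}\le\theta_jP .
  \end{equation}

  Call $(p',p'',y)$ a match if $p'\neq p''$, both $(p',y)$ and $(p'',y)$ lie in $T_j$, and their traces
  have the same $t$--type. We have $\sum_yr(y)=\theta_jPB$. Applying the Cauchy--Schwarz inequality
  twice, and then \eqref{eq:K}, we see that the number of matches is at least
  $$\sum_y\Bigl(\frac{r(y)^2}{K}-r(y)\Bigr)\ge
    B\Bigl(\frac{\theta_j^2P^2}{K}-\theta_jP\Bigr)\ge\frac{\theta_j^2P^2B}{2K}.$$
  Hence one pair $(p_{j+1}',p_{j+1}'')$ forms a match with at least $\theta_j^2B/(2K)$ tuples $y$.
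  These tuples satisfy (a) for $j+1$.

  The prime $p_{j+1}'$ is unramified in $F_j$, so $F_{j+1}\ne F_j$. For each of these $y$, Lemma
  \ref{lem:double} gives a $(qp_1'\cdots p_{j+1}'t,\,t,\,\mathfrak M)$--trace in $F_{j+1}$. There are
  four possibilities for $\mathfrak M$. Let $\idm_{j+1}$ be the most frequent one, and let $T_{j+1}$ be
  the set of those $y$ for which it occurs. By \eqref{eq:K},
  $$\theta_{j+1}\ge\frac{\theta_j^2}{8K}\ge z^{-2^{j+1}(j+8)},$$
  which completes the induction.

  The set $T_k$ is not empty. By (a) the field $F_k$ has degree $2^k$ and is unramified at the odd
  primes dividing $q$. Apply Lemma \ref{lem:end} to the odd part of $|q|$.
\end{proof}

\section{Upper bounds for class groups}
\label{sec:upper}

Proposition \ref{prop:box} tells us which factorizations are useful.

\begin{definition}
  A squarefree integer $d$ is \emph{$(z,k)$--admissible} if it has distinct prime factors
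  $p_1,\ldots,p_k$ with
  $$p_j\ge z^{2^j(j+8)}\quad(1\le j\le k)\qquad\mbox{and}\qquad p_1\cdots p_k\le|d|^{1/2}.$$
\end{definition}

\begin{proposition}\label{prop:index}
  Let $x$ exceed a suitable absolute constant. Let $k,N\ge1$ and $z$ satisfy
  \begin{equation}\label{eq:cond}
    z\ge\max\bigl(N,(\log x)^{k+1}\bigr)\qquad\mbox{and}\qquad 25N\log z\le2^k\log x .
  \end{equation}
  Then all but $O(x\log x/z)$ of the $(z,k)$--admissible $d$ with $x\le|d|<2x$ satisfy $I_n(d)>z$
  for every $n\le N$. The implied constant is absolute.
\end{proposition}
\begin{proof}
  We may assume that an admissible $d$ exists, so that $y:=z^2\le x^{1/4}$. Let $s(d)$ be the number
  of odd primes $p\le y$ with $(\frac dp)=1$, and let $\mu:=\sum_{2<p\le y}\frac{p-1}{2p}$. For two
  different primes $p,p'$ these conditions are independent modulo $pp'$. Summing over all integers
  $m$, we therefore get
  $$\sum_{|m|<2x}(s(m)-\mu)^2\ll x\pi(y)+y^2\pi(y)^2 .$$
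  Since $\mu\asymp\pi(y)$ and $z$ is large, all but $O(x/z)$ of our $d$ have $s(d)>\mu/2>5z$.
  Moreover $\sum_{|d|<2x}2^{\omega(d)}\ll x\log x$, so all but $O(x\log x/z)$ have
  $2^{\omega(d)}\le z$.

  Suppose that at least $x/z$ admissible $d$ have both properties and satisfy $I_n(d)\le z$ for some
  $n\le N$. Write each of them as $d=qp_1\cdots p_k$, with the $p_j$ as in the definition. Lemma
  \ref{lem:start} gives a rational $(d,p_1\cdots p_k,M\Z)$--trace with $M=(r_1r_2)^n$. There are at
  most $Ny^2\le z^5$ possible values of $M$, and $\log M\le4N\log z$.

  Let $P_j$ be the power of $2$ for which $p_j$ lies in $J_j:=[P_j,2P_j)\cap\Z$. There are at most
  $(\log x)^k$ choices for $(P_1,\ldots,P_k)$, and for each of them at most $4x/(P_1\cdots P_k)$
  choices for $q$. We take one box $J_1\times\cdots\times J_k$ for every $(M,q,P_1,\ldots,P_k)$ that
  occurs. Their total size is at most $4xz^5(\log x)^k\le xz^6$. Hence in one box our tuples
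  $(p_1,\ldots,p_k)$ have density at least $z^{-7}$.

  We have $\#J_j>p_j/2\geq z^{2^{j-1}(j+8)}$ and $2^{2k+5}\le(\log x)^{k+1}\le z$, so Proposition
  \ref{prop:box} applies. Since $|q|\ge x^{1/2}$, it yields
  $$2^k\log(x^{1/2}/20)\le2\log M\le8N\log z\le\tfrac8{25}\,2^k\log x .$$
  This is false for large $x$.
\end{proof}

A typical integer of size $x$ has about $\log(1/\delta)$ prime factors above $x^\delta$, and their
logarithms grow like the powers of $e$. We only need growth like the powers of $2$. So almost all
of these primes can be used.

\begin{lemma}\label{lem:typical}
  Let $0<\eps<1/4$ and let $\delta>0$ be sufficiently small in terms of $\eps$. Put
  $k:=\lfloor(1-2\eps)\log(1/\delta)\rfloor$ and suppose that $z:=(2x)^\delta\ge2$. Then all but
  $O_\eps(\delta^{\eps^2/10}x)$ squarefree $d$ with $x\le|d|<2x$ are $(z,k)$--admissible.
\end{lemma}
\begin{proof}
  Let $L:=\log(1/\delta)$. For $1\le j\le k$ let $E_j$ be the set of primes in
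  $[z^{2^j(j+8)},x^{\delta^\eps}]$, and let $\omega_j(m)$ count the prime factors of $m$ in $E_j$. If
  $\omega_j(d)>k-j$ for all $j$, we can choose distinct prime factors $p_k\in E_k,\ldots,p_1\in E_1$
  one after the other. Their product is at most $x^{k\delta^\eps}\le x^{1/2}$, so $d$ is admissible.

  By Mertens' theorem,
  $$\mu_j:=\sum_{p\in E_j}\frac1p=(1-\eps)L-j\log2-\log(j+8)+O(1).$$
  As $\log2<1$, this gives $k-j+\eps L/2\le\mu_j\le L$ for small $\delta$. Every multiplicative
  function $f$ with values in $[0,1]$ satisfies
  $$\sum_{m\le X}f(m)\ll X\exp\Bigl(\sum_{p\le X}\frac{f(p)-1}{p}\Bigr)$$
  with an absolute constant, see \cite[Chapter 0]{HaTe}. We take $f(m)=e^{-s\omega_j(m)}$ with
  $s:=\eps/2$ and use $e^{-s}-1\le-s+s^2/2$. The number of $m\le2x$ with $\omega_j(m)\le k-j$ is then
  $$\ll x\exp\bigl(s(\mu_j-\eps L/2)+(-s+s^2/2)\mu_j\bigr)\le x\exp(-\eps^2L/8).$$
  Summing over the $k\le L$ values of $j$ proves the lemma.
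\end{proof}

We now fix the parameters. Given $\gamma_1>\gamma_0$, choose $0<\eps<1/4$ such that
$\gamma_1(1+(1-2\eps)\log2)>1$. For $N\geq1$ put
\begin{equation}\label{eq:param}
  \delta:=N^{-\gamma_1},\qquad k:=\lfloor(1-2\eps)\log(1/\delta)\rfloor .
\end{equation}
For large $N$ we get $2^k\ge\frac12N^{\gamma_1(1-2\eps)\log2}\ge25N\delta$. This is the second
condition in \eqref{eq:cond} for $z=x^\delta$. Define
$$\A_N:=\{d: d\mbox{ is }(|d|^\delta,k)\mbox{--admissible}\}.$$
In the range $x\le|d|<2x$, every $((2x)^\delta,k)$--admissible $d$ lies in $\A_N$, and every element
of $\A_N$ is $(x^\delta,k)$--admissible.

\begin{theorem}\label{main}
  Let $\gamma>\gamma_1>\gamma_0$. There are constants $c>0$ and $n_0$ such that the following holds
  for every integer $n\ge n_0$.
  \begin{enumerate}
  \item For large $x$, at most $n^{-c}x$ squarefree $d$ with $|d|\le x$ lie outside $\A_n$.
  \item We have
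    $$\sum_{d\in\A_n,\ |d|\le x}h_n(d)\ll_n x^{3/2-n^{-\gamma}}.$$
  \end{enumerate}
\end{theorem}
\begin{proof}
  The first statement follows from Lemma \ref{lem:typical} by summing over dyadic ranges, with any
  $c<\gamma_1\eps^2/10$.

  For the second one apply Proposition \ref{prop:index} with $N=n$ and $z=x^\delta$. As $n$ is fixed,
  \eqref{eq:cond} holds for large $x$. By \eqref{eq:triv}, each $d$ with $x\le|d|<2x$ and $I_n(d)>z$
  contributes $O(x^{1/2-\delta}\log x)$. Each of the remaining $O(x^{1-\delta}\log x)$ elements of
  $\A_n$ in this range contributes $O(x^{1/2}\log x)$. The total is $O(x^{3/2-\delta}\log^2x)$. Since
  $\delta>n^{-\gamma}$, we finish by summing over dyadic ranges.
\end{proof}

For the mean rank no exceptional set is needed. Let $r_\ell(d)$ be the $\ell$--rank of $\Cl_d$.

\begin{corollary}\label{rank}
  Let $\gamma>\gamma_0$. For every sufficiently large prime $\ell$ and all large $x$, the mean of
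  $r_\ell(d)$ over all squarefree $d\neq1$ with $|d|\le x$ is at most
  $$\Bigl(\frac12-\ell^{-\gamma}\Bigr)\frac{\log x}{\log\ell}.$$
\end{corollary}
\begin{proof}
  Apply Theorem \ref{main} with an exponent $\gamma'\in(\gamma_0,\gamma)$. The set $\A_\ell$ contains at
  least half of the $d$. By concavity, the mean of $\log h_\ell(d)=r_\ell(d)\log\ell$ over this set is
  at most $(1/2-\ell^{-\gamma'})\log x+O_\ell(1)$. For the other $d$ use \eqref{eq:triv}. The claim
  follows because $\ell^{-\gamma'}/2>\ell^{-\gamma}$ for large $\ell$.
\end{proof}

Letting $N$ grow with $x$, we obtain a statement about a set of density one.

\begin{theorem}\label{exponent}
  Let $0<\kappa<1+\log2$. There is a constant $c>0$ such that all but $o(x)$ squarefree $d$ with
  $|d|\le x$ satisfy
  $$I_n(d)>\exp\bigl((\log|d|)^c\bigr)\quad\mbox{for every }n\le(\log|d|)^\kappa .$$
  In particular, the class group of almost every imaginary quadratic field $\Q(\sqrt d)$ has exponent
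  larger than $(\log|d|)^\kappa$.
\end{theorem}
\begin{proof}
  It suffices to treat $x\le|d|<2x$. Choose $\gamma_0<\gamma_1<1/\kappa$ and $0<c<1-\kappa\gamma_1$. Let
  $N:=(\log2x)^\kappa$, define $\delta$ and $k$ by \eqref{eq:param}, and put $z:=x^\delta$. For large $x$
  we have $z\ge\exp((\log2x)^c)$ and $k\le\log\log2x$, so \eqref{eq:cond} holds. By Lemma
  \ref{lem:typical} and Proposition \ref{prop:index}, all but
  $$O\bigl(\delta^{\eps^2/10}x+x\log x/z\bigr)=o(x)$$
  values of $d$ satisfy $I_n(d)>z$ for all $n\le N$. If $d<0$ and $n$ is the exponent of $\Cl_d$, then
  $I_n(d)=1$. This gives the last assertion.
\end{proof}

\section{Dihedral extensions}
\label{sec:dih}

We return to the counting problem. Let $Z^*(G;x)$ count those fields in $Z(G;x)$ whose normal closure
contains $\Q(\sqrt d)$ for some $d\in\A_\ell$. By Theorem \ref{main} this excludes a proportion
$O(\ell^{-c})$ of the quadratic fields.

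\begin{theorem}\label{dihedral}
  Let $\gamma>\gamma_1>\gamma_0$. For every sufficiently large prime $\ell$, and for $G=D_\ell$ or
  $G=D_\ell(2\ell)$, we have
  $$Z^*(G;x)\ll_\ell x^{(3/2-\ell^{-\gamma})a(G)}.$$
\end{theorem}
\begin{proof}
  We use the parametrization of \cite[Section 2]{Kl}. A dihedral field of degree $2\ell$, with quadratic
  subfield $\Q(\sqrt d)$ of discriminant $\Delta$, lies in the ray class field of $\Q(\sqrt d)$ modulo a
  positive integer $b$ with the following property. The field has absolute discriminant
  $|\Delta|^\ell b^{2(\ell-1)}$, and its $\ell$ subfields of degree $\ell$ have absolute discriminant
  $|\Delta|^{(\ell-1)/2}b^{\ell-1}$.

  The $\ell$--rank of the ray class group is at most $r_\ell(d)+2\omega(b)+2$. So a pair $(d,b)$ belongs
  to $O_\ell(\ell^{2\omega(b)}h_\ell(d))$ fields. For both groups the bound on the discriminant implies
  $|d|\le x^{a(G)}b^{-4/3}$. With $\sigma:=3/2-\ell^{-\gamma}\geq1$, Theorem \ref{main} gives
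  $$Z^*(G;x)\ll_\ell\sum_{b\geq1}\ell^{2\omega(b)}\bigl(x^{a(G)}b^{-4/3}\bigr)^{\sigma}
    \ll_\ell x^{\sigma a(G)}.\qedhere$$
\end{proof}

\end{document}
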